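\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Rc}{\operatorname{Rc}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\II}{\mathrm{I\!I}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HP}{\mathbb{HP}}

\begin{document}
\title[Positive Ricci curvature on $7$-manifolds]{Positive Ricci curvature on $7$-manifolds with torsion-free second homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct metrics of positive Ricci curvature by rescaling the fibres of singular sphere bundles. We prove that every closed simply connected $7$-manifold with torsion-free second homology carries such a metric.
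\end{abstract}

\maketitle

\section{Introduction}

In \cite{GL}, Gromov and Lawson showed that every closed simply connected $7$-manifold has a metric of positive scalar curvature. Whether the same is true for Ricci curvature is a long-standing question. Crowley and Wraith \cite{CW} answered it for $2$-connected manifolds, building on the surgery techniques of Sha--Yang \cite{SY} and Wraith \cite{Wraith}. When $b_2>0$, the examples known to us come from special constructions such as group actions, bundles, Sasakian structures, plumbings and connected sums, see for instance \cite{Nash,Burdick,Reiser1,Reiser2}. Even the manifolds with the cohomology ring of $S^2\times S^5$ are the subject of recent work, in which Reiser \cite{Reiser3} approaches them through free circle actions.

Here we prove that \emph{every closed simply connected smooth $7$-manifold $M$ with $H_2(M;\Z)$ torsion-free admits a metric of positive Ricci curvature}. The manifold need not be spin, and nothing is assumed about its Betti numbers, cup products, linking form or smooth structure. Torsion in $H_2$ is also allowed, provided that $M$ bounds a simply connected manifold $W$ with $H_2(M)\to H_2(W)$ an isomorphism. We do not settle the question for the $7$-manifolds that fail this last condition.

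Our starting point is the method used by Hladky \cite{Hladky} for quaternionic contact manifolds. He multiplies the vertical part of the metric by $\lambda^2$, expands the Ricci tensor in $\lambda$, and chooses $\lambda$ to make it positive. His vertical foliation need not be Riemannian, so the horizontal Ricci curvature contains a term $-\lambda^{-2}\tr_V\nabla T^\Sigma$ that is absent from the classical bundle construction of \cite{Nash}. The tensor $T^\Sigma$ records how the horizontal metric varies along the leaves. In \cite{Hladky} this term is an error to be bounded. We give it a favourable sign, and this lets us close up a bundle of $2$-spheres over a boundary whose own curvature is arbitrary.

In section 2, we collect some gluing results for weighted manifolds and write down a local model. In section 3, we use the rescaled metrics to turn a weighted base into a closed manifold of positive Ricci curvature. In section 4, we show that any submanifold of codimension at least $3$ can be removed from the base, and we construct the bases that we need. In section 5, we identify the resulting $7$-manifolds and prove the main theorem.

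\section{Basic properties of weighted manifolds}

In this section, we fix notation and establish the analytic facts used throughout. Second fundamental forms are taken with respect to the outward normal $\nu$, and a boundary is \emph{convex} if $\II>0$, as for a Euclidean ball. Two metrics with $\Rc>0$ are \emph{isotopic} if they are joined by a path of such metrics. We write $ds_n^2$ for the unit round metric on $S^n$, and $c,C$ for positive constants.

\begin{definition}
A weighted manifold $(B,g,h)$ is a Riemannian manifold together with a smooth function $h>0$. It is \emph{positive} if the tensor
\[ \cR=\Rc_g-2h^{-1}\nabla^2h \]
is positive definite.
\end{definition}

This is a Bakry--\'Emery tensor. It is unchanged when $g$ or $h$ is multiplied by a constant, and it equals $\Rc$ when $h$ is constant. The next lemma is due to Perelman \cite{Perelman} for constant $h$, and appears in general in Reiser--Tripaldi \cite{RT}. We include a proof because we shall need the form of the smoothing.

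\begin{lemma}\label{glue}
Let two positive weighted manifolds be glued along compact boundary components by an isometry that matches the weights. Suppose that
\[ S=\II_1+\II_2>0,\qquad \tr S+2h^{-1}(\partial_{\nu_1}h_1+\partial_{\nu_2}h_2)>0. \]
Then the union can be smoothed near the seam to a positive weighted manifold.
\end{lemma}

\begin{proof}
In normal coordinates about the seam, $g=dt^2+g_t$. At $t=0$ the derivative $\partial_tg_t$ jumps by $-2S$, and $\partial_th$ jumps by $-(\partial_{\nu_1}h_1+\partial_{\nu_2}h_2)$. Let $\beta$ be a smooth function of integral $1$ that is positive on $(-1,1)$ and zero elsewhere. Convolve $g_t$ and $h$ in $t$ with $\beta_\delta(t)=\delta^{-1}\beta(t/\delta)$, and return to the original data away from $t=0$ with a fixed cut-off.

Second derivatives in $t$ enter $\cR$ only through
\[ -\tfrac12\partial_t^2g_t-\left(\tfrac12\tr\partial_t^2g_t+2h^{-1}\partial_t^2h\right)dt^2. \]
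So the new tensor is $\beta_\delta(t)P+E$, where $P$ is uniformly positive definite and $E$ is bounded. On $|t|\ge(1-\theta)\delta$, the tensor $E$ differs from the original $\cR$ by $O(\theta+\delta)$. We fix $\theta$ so small that $E>0$ there for all small $\delta$. On $|t|\le(1-\theta)\delta$, the first term dominates as $\delta\to0$.
\end{proof}

This smoothing works uniformly in compact families and commutes with local isometries. In particular, suppose a hypersurface crosses the seam and is the fixed set of an isometric reflection defined near it. Then it stays totally geodesic, and its new metric is the smoothing of its old one.

The following is due to Burdick \cite{Burdick}; slowly varying cross-sections were used earlier by Colding and Naber \cite{CN}.

\begin{lemma}\label{collar}
Let $X$ have $\Rc>0$ and compact boundary $N$ with $\II\ge0$. Suppose the induced metric $g_0$ has $\Rc>0$ and is isotopic to $g_1$. Then after rescaling and a change in a collar, $X$ has $\Rc>0$ and convex boundary with induced metric $g_1$.
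\end{lemma}

\begin{proof}
A small conformal change, trivial on $N$, makes the boundary convex. Let $g_\sigma$ be the isotopy. Given $\theta>0$, choose $T$ and a function $\sigma\colon[1,T]\to[0,1]$ running from $0$ to $1$ with $|t\sigma'|+|t^2\sigma''|\le\theta$. For the metric $dt^2+\delta^2t\,g_{\sigma(t)}$ and unit vectors $Y$ tangent to $N$,
\[ \Rc(\partial_t,\partial_t)=\frac{\dim N+O(\theta)}{4t^2},\quad
\Rc(Y,Y)\ge\frac{c}{\delta^2t}-\frac{C}{t^2},\quad
|\Rc(\partial_t,Y)|\le\frac{C\theta}{\delta t^{3/2}}. \]
Thus $\Rc>0$ for small $\theta$ and $\delta$. The slices have principal curvatures $(1+O(\theta))/2t$. When the metric of $X$ is multiplied by $\delta^2$, its boundary has principal curvatures at least $c/\delta$. We attach the cylinder to it by Lemma \ref{glue} and rescale.
\end{proof}

Combining the two lemmas gives the following.

\begin{corollary}\label{reglue}
Let $X_1\cup_NX_2$ be closed with $\Rc>0$, where $N$ is totally geodesic and its metric $g_N$ has $\Rc>0$. If $\Phi$ is a diffeomorphism of $N$ with $\Phi^*g_N$ isotopic to $g_N$, then $X_1\cup_\Phi X_2$ admits a metric with $\Rc>0$.
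\end{corollary}

We now turn to the local model. It uses a concave weight to pay for convex warping functions, an exchange familiar from \cite{Wei,SY,Reiser1,HNW}. For a small constant $\alpha>0$ and $r>0$, set
\[ q=\frac{r^\alpha}{1+r^\alpha},\qquad s=1-q,\qquad a=q^{-1},\qquad f=rq,\qquad k=q^3. \]
For $p\ge0$ and $n\ge3$ with $p+n\le5$, we equip $\R^p\times(\R^n\setminus0)$ with
\begin{equation}\label{model}
g=a^2|dx|^2+dr^2+f^2ds_{n-1}^2,\qquad h=k.
\end{equation}

\begin{lemma}\label{modellemma}
If $\alpha$ is small enough, then \eqref{model} satisfies $\cR\ge c\,s\,r^{-2}g$. Furthermore, there are $\tau,\rho_0\in(0,\frac12)$ and a smooth function $\varphi\ge0$ on $[1-\tau,\infty)$, vanishing on $[1,\infty)$, with the following property. If $0<\rho\le\rho_0$ and $f,k$ are replaced by
\[ f_\rho=fe^{\varphi(r/\rho)},\qquad k_\rho=ke^{-3\varphi(r/\rho)}, \]
then the region $r\ge(1-\tau)\rho$ is positive and has convex boundary. The same choices work for all $p$ and $n$.
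\end{lemma}

\begin{proof}
The eigenvalues of $\cR$ in the radial, $\R^p$ and spherical directions are
\begin{align*}
\cR_1&=-p\frac{a''}{a}-(n-1)\frac{f''}{f}-2\frac{k''}{k},\\
\cR_2&=-\frac{a''}{a}-\frac{a'}{a}\Big((p-1)\frac{a'}{a}+(n-1)\frac{f'}{f}+2\frac{k'}{k}\Big),\\
\cR_3&=\frac{n-2}{f^2}-\frac{f''}{f}-\frac{f'}{f}\Big(p\frac{a'}{a}+(n-2)\frac{f'}{f}+2\frac{k'}{k}\Big).
\end{align*}
Since $rq'=\alpha qs$, we have
\[ \frac{r(q^j)'}{q^j}=j\alpha s,\quad \frac{r^2(q^j)''}{q^j}=-j\alpha s+O(\alpha^2s),\quad
\frac{rf'}{f}=1+\alpha s,\quad \frac{r^2f''}{f}=\alpha s+O(\alpha^2s). \]
Hence
\begin{gather*}
r^2\cR_1=\alpha s\,(7-p-n+O(\alpha)),\qquad r^2\cR_2=\alpha s\,(n-2+O(\alpha)),\\
r^2\cR_3=(n-2)(q^{-2}-1)+O(\alpha s).
\end{gather*}
As $q^{-2}-1\ge2s$, the first claim follows. We fix such an $\alpha<1/3$.

For $t<1$, define $\varphi$ by $\varphi'(t)=-4\exp(1-\tau/(1-t))$. On $[1-\tau,1]$ we then have $|\varphi'|\le4$ and $\varphi''\ge|\varphi'|/\tau$. The replacement changes $\cR_1$ by
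\[ \rho^{-2}\big((7-n)\varphi''+O(|\varphi'|)\big), \]
which is non-negative once $\tau$ is small. It changes $\cR_2$ by $(7-n)\varphi'a'/(\rho a)\ge0$. On $r\le\rho$ we have $\cR_3=(n-2)f_\rho^{-2}+O(\rho^{-2})$, and this is positive for small $\rho$ because $f_\rho/\rho\to0$. Finally, at $r=(1-\tau)\rho$ both $a'$ and $f_\rho'/f_\rho=(1+\alpha s)/r-4/\rho$ are negative, while $\nu=-\partial_r$.
\end{proof}

\begin{definition}
Let $L$ be the unit sphere $S^4$ or the quotient $\CP^2=S^5/S^1$ of the unit sphere. A \emph{horn} over $L$ is an end $(0,r_0)\times L$ with metric $dr^2+f^2g_L$ and weight $k$, up to constant factors.
\end{definition}

In both cases $\Rc_L\ge3g_L$, so horns are positive by the case $p=0$, $n=5$ of the lemma.

\section{Ricci curvature of the rescaled metrics}

Let $(B,g,h)$ be a weighted manifold and let $F$ be a compact $d$-manifold, possibly with boundary, with $\Rc_F=\mu g_F$. Consider a bundle over $B$ with fibre $F$ whose structure group is compact and acts by isometries. A connection splits the tangent bundle of the total space into horizontal and vertical parts. In the manner of \cite[\S3]{Hladky}, we introduce the family
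\[ g^\lambda=g\oplus\lambda^2h^2g_F. \]

\begin{lemma}\label{ricci}
If $X$ is horizontal and $U$ is vertical, both of unit length for $g^\lambda$, then as $\lambda\to0$,
\begin{align*}
\Rc^\lambda(X,X)&=\Rc_g(X,X)-d\,h^{-1}\nabla^2h(X,X)+O(\lambda),\\
\Rc^\lambda(X,U)&=O(\lambda),\\
\Rc^\lambda(U,U)&=\frac{\mu}{\lambda^2h^2}-\frac{\Delta h}{h}-(d-1)\frac{|\nabla h|^2}{h^2}+O(\lambda).
\end{align*}
The errors are uniform over compact sets and compact families of data. They vanish if the connection is flat.
\end{lemma}

\begin{proof}
The projection is a Riemannian submersion whose fibres are umbilic, with second fundamental form $-\langle\cdot,\cdot\rangle\nabla\log h$. O'Neill's integrability tensor and its horizontal divergence have size $O(\lambda)$. In O'Neill's formulas \cite[9.36]{Besse}, the terms that do not involve this tensor are those of a warped product.
\end{proof}

From now on, $D^3$ denotes a geodesic ball of angular radius $\pi/4$ in a round $3$-sphere, scaled so that its boundary is the unit sphere $S^2$.

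Horns will be filled using the adjoint action of $SU(3)$ on the unit sphere in its Lie algebra. This gives the standard decomposition
\begin{equation}\label{cartan}
S^7=D_1\cup D_2,\qquad \partial D_1=\partial D_2=SU(3)/T^2,
\end{equation}
where each $D_i$ is the disc bundle of a homogeneous rank $3$ vector bundle $\xi_i$ over $\CP^2$. Let $\gamma_t$ be the metric on $SU(3)/T^2$ obtained from the Killing metric $\gamma_1$ by multiplying it by $t$ along the fibres of $S(\xi_1)$. Its Ricci eigenvalues are $\frac1{3t}+\frac t{12}$ and $\frac12-\frac t{12}$, so they are at least $\frac13$ for $0<t\le1$. By symmetry, the same holds for $\xi_2$.

\begin{lemma}\label{flag}
The manifold $D_2$ has a metric with $\Rc>0$ whose boundary is convex and carries the metric $\gamma_1$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{ricci} to $D_2\to\CP^2$ with the invariant connection, $F=D^3$ and $h=1$. For small $\lambda$ we get $\Rc>0$ and $\II\ge0$. The boundary metric is isotopic to $\gamma_1$, so Lemma \ref{collar} applies.
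\end{proof}

\begin{definition}
A pair $(B,\xi)$ is \emph{admissible} if
\begin{itemize}
\item $B$ is a positive weighted manifold with convex boundary, compact apart from finitely many horns over $\CP^2$,
\item $\xi$ is an oriented Euclidean vector bundle of rank $3$, identified over each horn with the pull-back of $\xi_1$.
\end{itemize}
We form a closed manifold $M(B,\xi)$ from the sphere bundle $S(\xi)$ as follows. Over $\partial B$ we attach the disc bundle $D(\xi|_{\partial B})$, whose components we call \emph{caps}. We truncate each horn and attach a copy of $D_2$ by \eqref{cartan}.
\end{definition}

\begin{theorem}\label{collapse}
If $(B,\xi)$ is admissible, then $M(B,\xi)$ admits a metric with $\Rc>0$.
\end{theorem}

\begin{proof}
Choose a connection on $\xi$ that is the invariant one over the horns, and give $S(\xi)$ the metric $g^\lambda$. By Lemma \ref{ricci} with $d=2$, it has $\Rc>0$ over any fixed compact set once $\lambda$ is small.

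Over a horn, $g^\lambda$ is a multiple of $dr^2+cf^2\gamma_{t(r)}$, where $t(r)=C\lambda^2k^2/f^2$. The function $k/f$ is decreasing and is unbounded as $r\to0$. So $t(r_\lambda)=1$ at a unique point $r_\lambda$, and $r_\lambda\to0$ with $\lambda$. We truncate the horn there. For $r\ge r_\lambda$, the Ricci curvature along the slices is at least $cf^{-2}-Cr^{-2}$. Since $f/r\to0$, this is positive for $r\le r_1$, where $r_1$ is independent of $\lambda$. The radial Ricci curvature is $\cR_1>0$. The mixed terms vanish because $SU(3)/T^2$ has no non-zero invariant $1$-forms. When the slice $r=r_\lambda$ is rescaled to $\gamma_1$, its principal curvatures are $O(f(r_\lambda)/r_\lambda)$ and so tend to zero. We can therefore attach $D_2$ by Lemmas \ref{flag} and \ref{glue}.

On the caps, the metric $g^\lambda$ with base $\partial B$ and fibre $D^3$ need not have $\Rc>0$, so we let the horizontal metric vary along the fibres. Let $\vartheta$ be the polar angle on $D^3$ and put $\zeta=\cos\vartheta-\cos(\pi/4)$. Then $\zeta$ vanishes on $\partial D^3$ and $\Delta_{D^3}\zeta<0$. For a constant $\eta>0$, we use the metric
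\[ \tilde g=e^{2u}g^\lambda,\qquad u=\lambda\eta\zeta. \]
Horizontal geodesics preserve $\zeta$, so $\nabla^2u(X,X)=0$. Moreover $du$ and $\nabla^2u(X,U)$ are $O(\eta)$, while $\nabla^2u(U,U)=O(\eta/\lambda)$ and $\Delta u=\eta\lambda^{-1}h^{-2}\Delta_{D^3}\zeta$. The formula for a conformal change now gives
\begin{equation}\label{cap}
\begin{gathered}
\widetilde{\Rc}(X,X)=\Rc^\lambda(X,X)+\eta\Big(\frac{|\Delta_{D^3}\zeta|}{\lambda h^2}+O(1)\Big),\\
\widetilde{\Rc}(X,U)=O(1),\qquad \widetilde{\Rc}(U,U)\ge c\lambda^{-2}.
\end{gathered}
\end{equation}
As $\Rc^\lambda(X,X)$ is bounded, $\widetilde{\Rc}>0$ for small $\lambda$.

The two metrics agree on $S(\xi|_{\partial B})$. The sum of their second fundamental forms is $\II_{\partial B}+O(\eta)$ on horizontal vectors, at least $c/\lambda$ on unit vertical vectors, and $O(\lambda)$ on mixed pairs. We choose first $\eta$ and then $\lambda$ small, and apply Lemma \ref{glue}.
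\end{proof}

The dominant horizontal term in \eqref{cap} is the counterpart of the term $-\lambda^{-2}\tr_V\nabla T^\Sigma$ in \cite{Hladky}. Because of it, no assumption on the intrinsic curvature of $\partial B$ is needed.

\section{A removal theorem}

In this section, we produce admissible bases with complicated topology. The removal of points from a round sphere is the construction of Sha and Yang \cite{SY}. The slow decay of the model \eqref{model} allows us to remove arbitrary submanifolds.

\begin{theorem}\label{removal}
Let $B$ be a positive weighted manifold of dimension at most $5$ whose boundary is convex or empty. Let $Z$ be a compact submanifold of codimension $n\ge3$ that meets $\partial B$ orthogonally, with $\partial Z=Z\cap\partial B$. Then the complement of an open tubular neighbourhood of $Z$, with corners rounded, has a positive weighted structure with convex boundary. This agrees with the given structure outside any prescribed neighbourhood of $Z$.
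\end{theorem}

\begin{proof}
Identify a neighbourhood of $Z$ with a normal disc bundle, so that the differential along $Z$ is the identity and $\partial B$ corresponds to the part over $\partial Z$. Let $r$ be the fibre radius and let $\bar g=g_Z+dr^2+r^2ds_{n-1}^2$ be the metric defined by the normal connection. Then $g=\bar g$ along $Z$. For $m>0$, put
\[ \bar g_m=a(r/m)^2g_Z+dr^2+m^2f_{\rho_0}(r/m)^2ds_{n-1}^2. \]
Let $\chi(r)$ be a cut-off equal to $1$ for $r\le\delta$ and $0$ for $r\ge2\delta$. Let $\psi=\delta\psi_0(\operatorname{dist}(\cdot,\partial Z)/\delta)$ on $Z$, where $\psi_0$ is compactly supported and $\psi_0(t)=t$ near $0$. If $Z$ is closed, take $\psi=0$. On the region $r\ge(1-\tau)\rho_0m$, define
\begin{gather*}
g_m=e^{2u}\big(g+\chi\cdot(\bar g_m-\bar g)\big),\qquad h_m=h\big(1+\chi\cdot(k_{\rho_0}(r/m)-1)\big),\\
u=-\Lambda\,\chi\,\psi\,s(r/m).
\end{gather*}
The constants $\Lambda$, $\delta$ and $m$ will be chosen in this order. Below, $s$ stands for $s(r/m)$.

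Consider a point with $r\le\delta$. Choose coordinates on $Z$ that are orthonormal at its foot point and in which $\partial Z$ is a hyperplane, together with an orthonormal frame for the normal bundle. Dilate by $1/r$ and normalize $h$ to be $1$ at the point. Let $j_0$ be the $2$-jet of the flat metric with weight $1$. The $2$-jet of $(g,h)$ is then $j_0+e$ with $e=O(r)$. The $2$-jet of the model of Lemma \ref{modellemma}, with $\rho=\rho_0$ and at scale $m$, is $j_0+e'$ with $e'=O(s)$. The jets $j_0+e'$ lie in a fixed compact set of jets of weighted metrics. If we ignore $u$, the jet of $(g_m,h_m)$ is $j_0+e+e'+O(sr)$. For any smooth function $G$ of jets, the value at this last jet is therefore
\begin{equation}\label{jets}
G(j_0+e)+G(j_0+e')-G(j_0)+O(sr),
\end{equation}
with a constant independent of $m$ and of small $\delta$.

First let $G$ be the second fundamental form of $\partial B$. It vanishes at $j_0$ and at $j_0+e'$. After undoing the dilation, we find that $\II$ has changed by $O(s)$. On $\partial B$ we have $u=0$ and $\partial_\nu u\ge c\Lambda s$. So we can fix $\Lambda$, independently of $\delta$ and $m$, such that $\partial B$ is convex for $g_m$ on $r\le\delta$.

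Next let $G=\cR$. The first term of \eqref{jets} is positive, the second is at least $cs$ by Lemma \ref{modellemma}, and the third is zero. In the dilated chart, the $2$-jet of $u$ is $O(\Lambda s\delta)$. Hence
\[ r^2\cR(g_m,h_m)\ge s\big(c-C(1+\Lambda)\delta\big)g_m, \]
which is positive for small $\delta$. For small $\delta$ the new face $r=(1-\tau)\rho_0m$ is also convex, since it is convex in the model. On $r\ge\delta$, the pair $(g_m,h_m)$ converges smoothly to $(g,h)$ as $m\to0$. So positivity and convexity hold there for small $m$.

It remains to round the corner, where two convex faces meet transversally. If $\phi$ is a defining function for one of them, negative inside, then $e^{C\phi}-1$ has positive definite Hessian near the corner for large $C$. A regularized maximum of these two functions has positive definite Hessian and non-zero gradient, so its zero set is smooth and convex.
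\end{proof}

The same estimate creates horns. By a \emph{cone point} we mean the image, in the quotient of a Riemannian $6$-manifold by an isometric circle action, of a fixed point at which the action is scalar multiplication on $\C^3$.

\begin{lemma}\label{horn}
Let $B$ be $5$-dimensional, with constant weight and $\Rc>0$ in a punctured neighbourhood of a point $x$. If $x$ is a smooth point or a cone point, then this neighbourhood can be changed near $x$, preserving positivity, to end in a horn over $S^4$ or $\CP^2$ respectively.
\end{lemma}

\begin{proof}
After dilation by $1/r$, the metric differs from $\bar g=dr^2+r^2g_L$ by $O(r)$ in $C^2$. We repeat the previous proof on $r\ge m$, with $f,k$ in place of $f_{\rho_0},k_{\rho_0}$ and with $j_0$ the jet of $\bar g$. The tensor $\Rc_L$ cancels in $\cR(j_0+e')-\cR(j_0)$, so this difference is still at least $cs$. On $m\le r\le2m$, the dilated data differ from an exact horn by $O(m)$ in $C^2$. A cut-off therefore joins them to that horn.
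\end{proof}

Let $\Sigma\CP^2$ denote the suspension of $\CP^2$. The next construction follows the treatment of projective spaces by Cheeger \cite{Cheeger} and Perelman \cite{Perelman}, and the weighted connected sums of \cite{HNW,RT}.

\begin{lemma}\label{base}
The regular part of a connected sum of finitely many copies of $\Sigma\CP^2$ has a positive weighted structure whose ends are horns over $\CP^2$. It can be chosen to contain a neighbourhood of a closed hemisphere of the unit sphere $S^5$, with weight $1$.
\end{lemma}

\begin{proof}
Let $S^1$ act by scalar multiplication on the complex coordinates of $S^6\subset\C^3\oplus\R$. The quotient is $\Sigma\CP^2$. From the splitting $S^6=S^4\times D^2\cup D^5\times S^1$, we see that the complement of a ball in $\Sigma\CP^2$ is
\[ P=(S^4\times D^2)/S^1. \]
Let $g_D$ be the metric of a spherical cap smaller than a hemisphere, and let $z$ be the $\C^2$-coordinate on $S^4$. We give $P$ the quotient of the metric
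\[ ds_4^2+(1-\epsilon|z|^2)^2g_D. \]

By O'Neill's formula, the Ricci curvature of $P$ in the direction of a unit horizontal vector $X$ is at least $E(X,U)=\Rc(X,X)-\sec(X,U)$, where $U$ is the unit vertical vector. We regard $E$ as a function on the compact closure of the set of such pairs. For $\epsilon=0$ we have $E\ge0$, with equality only if $X$ and $U$ span $TD^2$. This forces $z=0$. At these pairs, $E=-\Delta_{S^4}(1-\epsilon|z|^2)=8\epsilon$. So $\partial_\epsilon E>0$ on the zero set, and $P$ has $\Rc>0$ away from its two cone points for small $\epsilon>0$.

The boundary of $P$ has $\II\ge0$. For $\epsilon=0$ it is the quotient $(S^4\times S^1)/S^1$ of a product. This has positive curvature and tends to the round $S^4$ as the circle is lengthened. So Lemma \ref{collar} makes $\partial P$ round and convex. We turn the cone points into horns by Lemma \ref{horn}.

Now use Lemma \ref{horn} to create horns over $S^4$ at finitely many points of an open hemisphere of $S^5$. Truncate each at a small radius $r$ and attach a copy of $P$, with metric and weight scaled to match. Its principal curvatures are at least $c/f(r)$ and its weight is constant near the boundary. On the side of the horn, $f'/f$ and $k'/k$ are $O(1/r)$. Since $f/r\to0$, Lemma \ref{glue} applies.
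\end{proof}

Our last geometric lemma will be used to change the framings of surgeries. Undoing a twist by a path of connections with small fibres is an idea found in \cite{Wraith} and \cite{BNS}.

\begin{lemma}\label{twist}
Let $B'$ be obtained from the unit sphere $S^4$, with weight $1$, by removing finitely many points as in Theorem \ref{removal}, using normal coordinates. Let $g_N$ be the metric of Theorem \ref{collapse} on $N=M(B',B'\times\R^3)$, with the trivial connection. Given a smooth map $A\colon D^3\to SO(4)$ equal to $1$ near $\partial D^3$, let $\Phi_A$ act on one cap $S^3\times D^3$ by
\[ \Phi_A(x,y)=(A(y)x,y) \]
and as the identity elsewhere. If first $m$ and then $\lambda$ is small enough, then $\Phi_A^*g_N$ is isotopic to $g_N$.
\end{lemma}

\begin{proof}
The claim depends only on the isotopy classes of $g_N$ and $\Phi_A$, so we first deform $g_N$ near the chosen cap. Seams are smoothed throughout by the family version of Lemma \ref{glue}.

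The base of the cap is a round $S^3$ with constant weight. By \eqref{cap}, we may therefore decrease $\eta$ to $0$, and the cap becomes a Riemannian product. Dilate by $1/m$ and rename $\lambda/m$ as $\lambda$. Next to the cap, the metric is now
\[ dr^2+\tilde f^2ds_3^2+\lambda^2k_{\rho_0}^2ds_2^2, \]
where $\tilde f\to f_{\rho_0}$ in $C^2$ on $r\le2$ as $m\to0$. So we may deform the base until $\tilde f=f_{\rho_0}$ on $r\le1$.

The function $k/r$ is decreasing and is unbounded as $r\to0$. For a small constant $\kappa$, define $\rho_\lambda$ by $\lambda k(\rho_\lambda)=\kappa\rho_\lambda$. Then $\rho_\lambda\to0$ with $\lambda$. We let $\rho$ decrease from $\rho_0$ to $\rho_\lambda$ in
\[ dr^2+f_\rho^2ds_3^2+\lambda^2k_\rho^2ds_2^2,\qquad (1-\tau)\rho\le r\le1, \]
always attaching a product cap. The Ricci curvature along $\partial_r$ and $S^3$ is positive by Lemma \ref{modellemma}. Along $S^2$ it is $(\lambda k_\rho)^{-2}+O(r^{-2})$, uniformly in $\rho$. Since $\lambda k_\rho\le2\kappa r$, this is at least $r^{-2}$ for small $\kappa$. At the seam we have $f_\rho'<0$ and $|\lambda k_\rho'|\le C\kappa<\cos(\pi/4)$, so Lemma \ref{glue} applies. We fix such a $\kappa$.

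Now take $\rho=\rho_\lambda$, and view the region $\rho\le r\le2\rho$ as a trivial $S^3$-bundle over $[1,2]\times S^2$ with coordinate $t=r/\rho$. After dilation by $1/\rho$, the base converges smoothly to $dt^2+\kappa^2t^{6\alpha}ds_2^2$ as $\lambda\to0$. The fibres have radius $q(\rho)(t^{1+\alpha}+o(1))$, where $q(\rho)\to0$. The horizontal Ricci curvature is bounded below by a positive constant, by Lemma \ref{modellemma} and the previous paragraph.

After an isotopy of $\Phi_A$, we may assume that $A$ is supported in a fixed ball in $(1,2)\times S^2$. Consider the connections $\sigma A^{-1}dA$ for $0\le\sigma\le1$. By Lemma \ref{ricci}, with $F=S^3$ and with $q(\rho)$ as the small parameter, they all give metrics with $\Rc>0$ once $\lambda$ is small. This path joins our metric to its pull-back by $\Phi_A$.
\end{proof}

\section{Simply connected $7$-manifolds}

We shall recognize the manifolds $M(B,\xi)$ through the $8$-manifolds that they bound. Homology has integer coefficients unless stated otherwise.

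\begin{definition}
A \emph{handlebody} is a compact oriented $8$-manifold $W$ such that $W$ and $\partial W$ are simply connected, $H_3(W)=0$, $H_4(W)$ is free and $H_i(W)=0$ for $i>4$.
\end{definition}

For a handlebody, Whitehead's exact sequence \cite{Whitehead} reads
\[ H_4(W)\xrightarrow{\ b\ }\Gamma(H_2(W))\longrightarrow\pi_3(W)\longrightarrow0. \]
Here $\Gamma(H)$ is the target of the universal quadratic map $\gamma\colon H\to\Gamma(H)$. If elements $x_i$ generate $H$, then the $\gamma(x_i)$ and $\gamma(x_i+x_j)$ generate $\Gamma(H)$. If a map from $\CP^2$ sends the class of a line to $x$, then $b$ sends the image of $[\CP^2]$ to $\pm\gamma(x)$. We write $Q$ for the intersection form on $H_4(W)$, and regard $p_1$ and $w_2$ as homomorphisms on $H_4(W)$ and $H_2(W)$.

The following classification is a standard application of the methods of Smale and Wall.

\begin{lemma}\label{class}
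Suppose that the groups $H_2$ and $H_4$ of two handlebodies $W,W'$ are identified so that $w_2=w_2'$ and $b=b'$. Then for all $y\in H_4$,
\begin{equation}\label{cong}
(p_1-p_1')(y)\equiv2(Q-Q')(y,y)\pmod4.
\end{equation}
If also $Q=Q'$ and $p_1=p_1'$, then $W$ and $W'$ are diffeomorphic.
\end{lemma}

\begin{proof}
By \cite{Smale}, $W$ has a handle decomposition with the least number of handles that its homology allows. The handles of index at most $3$ form a thickening $W_3$ of the Moore space with second homology $H_2$. The other handles have index $4$, and after handle slides they represent any given basis $y_i$ of $H_4$. The same applies to $W'$.

Thickenings of dimension $8$ of a $3$-complex are classified by their stable tangent bundles \cite{Wall}. For our Moore space, such a bundle is determined by $w_2$. So we may identify $W_3$ with $W_3'$, preserving orientation and the identification of $H_2$. The boundary $\partial W_3$ is simply connected, with $H_3=0$ and $\pi_3=\Gamma(H_2)$. In both $W$ and $W'$, the $i$th $4$-handle is attached along a sphere in the class $b(y_i)$. The linking numbers of these spheres are the off-diagonal entries of the intersection form.

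Join corresponding attaching spheres by generically immersed cylinders in $\partial W_3\times[0,1]$. After adding local double points, each cylinder has self-intersection number zero, so the Whitney trick makes it embedded. In codimension at least $3$, concordant embeddings are ambient isotopic \cite{Hudson}. Thus the two $i$th handles, taken on their own, differ only by a change of framing in $\pi_3SO(4)$. This changes $(Q(y_i,y_i),p_1(y_i))$ by the Euler and Pontryagin numbers $(e,p_1)$ of the corresponding bundle over $S^4$. These numbers identify $\pi_3SO(4)$ with the pairs of integers satisfying $p_1\equiv2e\pmod4$. Both sides of \eqref{cong} are additive modulo $4$, so \eqref{cong} follows.

If $Q=Q'$, then distinct cylinders have intersection number zero, and the Whitney trick also makes them disjoint. So the two attaching links are isotopic. If in addition $p_1=p_1'$, their framings agree.
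\end{proof}

We next realize the homotopy invariants by an admissible pair.

\begin{lemma}\label{realize}
Let $H$ be a finitely generated abelian group and let $w\colon H\to\Z/2$ be a homomorphism. There is an admissible pair $(B,\xi)$, with $B$ containing a round hemisphere as in Lemma \ref{base}, such that $M(B,\xi)$ bounds a handlebody $W'$ with the following properties:
\begin{enumerate}
\item $W'$ is the union of $D(\xi)$, with the horns truncated, and one $8$-disc for each horn,
\item $H_2(W')=H$, $w_2=w$ and $b$ is surjective,
\item if $Y_0,\dots,Y_l$ are the components of $\partial B$, then $Y_1,\dots,Y_l$ form a basis of $H_4(W')$.
\end{enumerate}
Furthermore, $(H_4(W'),b)$ can be replaced by $(H_4(W')\oplus\Z^j,b\oplus0)$ for any $j$.
\end{lemma}

\begin{proof}
Choose a surjection $\Z^n\to H$, and let $\mathcal A_0$ be a basis of its kernel. Let $\mathcal A_1$ consist of the standard basis vectors of $\Z^n$ and their pairwise sums, and let $\mathcal A$ be the disjoint union of $\mathcal A_0$ and $\mathcal A_1$. Let $\hat B_0$ be a connected sum of copies of $\Sigma\CP^2$, one for each $v\in\mathcal A$. Then $H_2(\hat B_0)=H_4(\hat B_0)=0$, and $H_3(\hat B_0)$ is free on the suspended lines $C_v=\Sigma\CP^1$. The regular part of $\hat B_0$ is simply connected, and its second homology has a basis of lines dual to the $C_v$.

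In the regular part, and away from the hemisphere, we choose the following disjoint submanifolds:
\begin{itemize}
\item a point,
\item $2$-spheres $S_1,\dots,S_n$ such that $S_i\cdot C_v$ is the $i$th coordinate $v_i$ of $v$,
\item for each $v\in\mathcal A_1$, a line $T_v$ in a cross-section $\CP^2$ of the $v$th summand, closer to one of the cone points than all the previous choices.
\end{itemize}
Let $K$ be their union. Lemma \ref{base} and Theorem \ref{removal} give a positive weighted structure with convex boundary on the complement $B$ of a tubular neighbourhood of $K$ in the regular part. Let $\hat B\subset\hat B_0$ be $B$ together with the cone points. Both $B$ and $\hat B$ are simply connected.

Since $H_i(\hat B_0,\hat B)\cong H^{5-i}(K)$, we have $H_5(\hat B)=0$ and exact sequences
\begin{gather*}
0\to\Z\to H^0(K)\to H_4(\hat B)\to0,\\
0\to H_3(\hat B)\to H_3(\hat B_0)\to H^2(K)\to H_2(\hat B)\to0.
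\end{gather*}
The first shows that $Y_1,\dots,Y_l$ form a basis of $H_4(\hat B)$. In the second, $H^2(K)$ is free on the meridians $\mu_i$ of $S_i$ and $\mu_v$ of $T_v$. The class $C_v$ maps to $\sum v_i\mu_i$ if $v\in\mathcal A_0$, and to $\mu_v+\sum v_i\mu_i$ if $v\in\mathcal A_1$. These elements are independent, so $H_3(\hat B)=0$ and $H_2(\hat B)=H$.

For $v\in\mathcal A_1$, take a cross-section $\CP^2$ slightly further from the cone point than $T_v$. It lies in $\hat B$. The cone on a generic line in it meets $K$ exactly once, in $T_v$. So this line represents $\pm\mu_v$, which is the image of $\mp v$ in $H$. It follows that $b$ is surjective.

We now truncate the horns and choose $\xi$. By \eqref{cartan}, $w_2(\xi_1)=w_2(\CP^2)$. Regarding $w$ as a class in $H^2(\hat B;\Z/2)$, we see that $w_2(B)+w|_B$ restricts to $w_2(\xi_1)$ on each end. The fibre of $w_2\colon BSO(3)\to K(\Z/2,2)$ is $3$-connected, and $H^5(B,\text{ends})=0$ because $B$ has other boundary components. So the bundles $\xi_1$ extend to a bundle $\xi$ with $w_2(\xi)=w_2(B)+w|_B$.

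At each end, attach a disc $D^8$ to $D(\xi)$ along $D_1\subset\partial D^8$. The result $W'$ has boundary $M(B,\xi)$ and is homotopy equivalent to $\hat B$. Its boundary is simply connected by van Kampen's theorem, since $S(\xi)$, the caps and $D_2$ are. We have $w_2(W')=w$ because $H^2(\hat B;\Z/2)\to H^2(B;\Z/2)$ is injective. Finally, each further point added to $K$ adds a spherical generator to $H_4$, and $b$ vanishes on such a generator.
\end{proof}

It remains to adjust $Q$ and $p_1$. An embedded arc $\ell$ in $B$ joining two components of $\partial B$ determines a properly embedded $4$-disc $\Delta_\ell=D(\xi|_\ell)$ in $W'$. The normal bundle of this disc gives a preferred framing of $\partial\Delta_\ell$.

\begin{lemma}\label{surgery}
For any finite set of disjoint arcs $\ell$, the result of surgery on $M(B,\xi)$ along the spheres $\partial\Delta_\ell$, with arbitrary framings, admits a metric with $\Rc>0$.
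\end{lemma}

\begin{proof}
Let $S^4$ be the boundary of the round hemisphere. After an isotopy, each arc meets $\partial B$ orthogonally and crosses $S^4$, and near each crossing it is a geodesic orthogonal to $S^4$. Remove the arcs by Theorem \ref{removal} to obtain $B''$. Then $M(B'',\xi)$ is the result of the surgeries with the preferred framings, in which $\partial\Delta_\ell\times D^4$ is replaced by $\Delta_\ell\times S^3$. It has a metric with $\Rc>0$ by Theorem \ref{collapse}.

Near $S^4$, we use the exponential map for the tubular neighbourhoods and a trivial connection on $\xi$. The function $\psi$ in Theorem \ref{removal} vanishes there, and the whole construction is locally invariant under reflection in $S^4$. So the part $N$ of $M(B'',\xi)$ lying over $S^4$ is a totally geodesic separating hypersurface. Its metric is the result of the same construction applied to $S^4$ and the crossing points. We take the parameters small enough for this construction as well. Then $g_N$ has $\Rc>0$ and Lemma \ref{twist} applies to it.

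For each arc, choose one crossing point $x_\ell$ and a map $A_\ell\colon D^3\to SO(4)$ as in that lemma. Cut along $N$ and reglue by the composite of the $\Phi_{A_\ell}$. By Corollary \ref{reglue}, the new manifold admits a metric with $\Rc>0$. The regluing affects only the pieces $\Delta_\ell\times S^3=\ell\times D^3\times S^3$, each of which is cut along $\{x_\ell\}\times D^3\times S^3$. The new piece is again a linear $S^3$-bundle over $\Delta_\ell$. Its trivialization differs over $\partial\Delta_\ell$ from the old one by $\pm[A_\ell]\in\pi_3SO(4)$. Thus we have changed the framings by these classes, which are arbitrary.
\end{proof}

We can now assemble these results.

\begin{theorem}\label{main}
Let $M$ be a closed simply connected smooth $7$-manifold. Suppose that $M$ bounds a compact simply connected manifold $W$ such that $H_2(M)\to H_2(W)$ is an isomorphism. Then $M$ admits a metric of positive Ricci curvature.
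\end{theorem}

\begin{proof}
The group $\pi_3(W)$ is generated by finitely many embedded spheres, whose normal bundles are trivial since $\pi_2SO(5)=0$. After surgery on them we may assume $\pi_3(W)=0$, and hence $H_3(W)=0$. Then $H_i(W,M)=0$ for $i\le3$, so $H^j(W)=0$ for $j\ge5$. Thus $W$ is a handlebody, and its map $b$ is surjective.

Take $W'$ from Lemma \ref{realize} with the same $H_2$ and $w_2$. Since $b$ and $b'$ are surjections from free abelian groups, each factors through the other. Hence $b\oplus0$ and $0\oplus b'$ differ by an automorphism of $H_4(W)\oplus H_4(W')$. We can enlarge $H_4(W)$ in this way by interior connected sums with $\HP^2$, and $H_4(W')$ by the last part of Lemma \ref{realize}. So we may assume that $H_4(W)=H_4(W')$ and $b=b'$.

For an arc $\ell$, define $v_\ell(y)=y\cdot\Delta_\ell$. Let $y_i^*$ be the basis dual to $Y_1,\dots,Y_l$. With suitable orientations, an arc from $Y_i$ to $Y_0$ gives $v_\ell=y_i^*$, and an arc from $Y_i$ to $Y_j$ gives $v_\ell=y_i^*-y_j^*$. The forms $v\otimes v$, for $v$ of these two kinds, generate all symmetric integral bilinear forms on $H_4$. Also
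\[ (v\otimes v,2v)+(-v\otimes v,2v)=(0,4v). \]
By \eqref{cong}, there are therefore disjoint arcs $\ell$ and signs $\epsilon_\ell,\epsilon_\ell'$ such that
\begin{equation}\label{solve}
Q=Q'-\sum_\ell\epsilon_\ell\,v_\ell\otimes v_\ell,\qquad
p_1=p_1'-2\sum_\ell\epsilon_\ell\epsilon_\ell'\,v_\ell.
\end{equation}

Form $W''$ by attaching a $4$-handle to $W'$ along each $\partial\Delta_\ell$. The cores of the handles close up the discs $\Delta_\ell$ to disjoint $4$-spheres $\sigma_\ell$. We choose the framings so that $\sigma_\ell\cdot\sigma_\ell=\epsilon_\ell$ and $p_1(\sigma_\ell)=2\epsilon_\ell'$. Then $W''$ is a handlebody with the same $H_2$ and $w_2$, and $b(\sigma_\ell)=0$. The orthogonal complement of the $\sigma_\ell$ in $H_4(W'')$ consists of the classes
\[ y-\sum_\ell\epsilon_\ell\,v_\ell(y)\,\sigma_\ell,\qquad y\in H_4(W'). \]
By \eqref{solve}, the invariants $b$, $Q$ and $p_1$ on this complement are those of $W$. Each $\sigma_\ell$ spans a summand with the invariants of $\epsilon_\ell\HP^2$. By Lemma \ref{class}, $W''$ is diffeomorphic to an interior connected sum of $W$ with copies of $\pm\HP^2$. Hence $M$ is diffeomorphic to $\partial W''$, and Lemma \ref{surgery} completes the proof.
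\end{proof}

\begin{theorem}\label{free}
Every closed simply connected smooth $7$-manifold $M$ with $H_2(M)$ torsion-free admits a metric of positive Ricci curvature.
\end{theorem}

\begin{proof}
That $M$ bounds as in Theorem \ref{main} is known from Kreck's work on these manifolds \cite{Kreck}. We recall the argument. Choose a map from $M$ to $X=(\CP^\infty)^n$ that is an isomorphism on $H_2$. Write $H^*(X;\Z/2)=\Z/2[x_1,\dots,x_n]$. We may arrange that $w_2(M)$ is pulled back from $w=0$ or $w=x_1$. Then $M$ defines a class in the $w$-twisted spin bordism group $\Omega_7^{\mathrm{Spin}}(X;w)$.

In the Atiyah--Hirzebruch spectral sequence, the only term of total degree $7$ is $H_6(X;\Z/2)$. The differentials $d_2$ into and out of it are dual to $Sq^2+w$, the incoming one being preceded by the surjective reduction modulo $2$ \cite{Teichner}. On $\Z/2[x]$, the operator $Sq^2$ has homology only in degree $0$, and $Sq^2+x$ has none. By the K\"unneth formula, the term dies and the bordism group is zero.

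So $M$ bounds a twisted spin manifold $W$ over $X$. After interior surgeries, $W$ is simply connected and $H_2(W)\to H_2(X)$ is an isomorphism. Theorem \ref{main} now applies.
\end{proof}

In particular, every closed simply connected manifold with the integral cohomology ring of $S^2\times S^5$ has a metric of positive Ricci curvature. So does every closed simply connected manifold with holonomy $G_2$ and torsion-free $H^3$.

We end with the limitation of the method. Every $7$-manifold produced by Lemma \ref{surgery} bounds a handlebody with the same second homology, so Theorem \ref{main} describes exactly what this construction can reach. When $H_2(M)$ has torsion, the class of $M$ in the twisted spin bordism of $K(H_2(M),2)$ need not vanish. The manifolds for which it is non-zero would require further building blocks.

\end{document}
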